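\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sing}{\mathrm{Sing}}
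\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}

\title{On a spectral sequence for the $G$-theory of noetherian stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Levine and Serp\'e constructed a spectral sequence from higher Chow groups of Bredon type to equivariant $G$-theory, for a finite group acting on a scheme of finite type over a field in which the order of the group is invertible. We extend their theorem to all noetherian algebraic stacks, with no base ring and no condition on the stabilizers. The layers of the homotopy coniveau tower are cycle complexes with coefficients in the Grothendieck groups of the residual gerbes, and the resulting spectral sequence converges strongly when the stack has finite dimension. The main step is a localization theorem for these complexes which needs no sheafification. In particular, Bloch's cycle complexes satisfy localization on every noetherian scheme.
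\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two kinds of cycle theory have been attached to group actions. The first is modelled on the Borel construction. It is due to Totaro \cite{To} and Edidin--Graham \cite{EG}, and was extended to algebraic stacks by Kresch \cite{Kr}. It sees only part of the $K$-theory of coherent sheaves. For a finite group $H$, for instance, the rational Chow group of $BH$ has rank one, while $G_0(BH)$ is the whole representation ring.

The second kind is modelled on Bredon homology and was introduced by Levine and Serp\'e \cite{LS}. They consider a finite group $H$ acting on a scheme of finite type over a field $k$, with $\#H$ invertible in $k$. Their main theorem identifies the layers of the homotopy coniveau tower of equivariant $G$-theory with complexes of cycles having representations of the isotropy groups as coefficients. This gives an equivariant form of the spectral sequence of Bloch--Lichtenbaum and Friedlander--Suslin \cite{BL,FS}. They suggest that there should be an extension to linear algebraic groups and to stacks which are not quotients.

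We prove the theorem for every noetherian algebraic stack $X$. The group $G_0(\cG_x)$ of the residual gerbe at a point $x$ serves as the coefficient group at $x$. Dimension is measured by a \emph{weak dimension function} $\delta$. Such a function always exists, and over a field one may take the usual dimension. Put
\[
z_p(X,r)=\bigoplus_y G_0(\cG_y),
\]
where $y$ runs over the points of $X\times\Delta^r$ with $\delta(y)=p+r$ whose closure meets all faces in at most the expected dimension. These groups form a complex, with homology $CH_p(X,r)$. Theorem~\ref{thm:main} says that this complex is the $p$-th layer of the homotopy coniveau tower of $G(X)$. If $\delta$ is bounded, which can be arranged whenever $X$ has an atlas of finite dimension, we obtain a strongly convergent spectral sequence
\begin{equation}\label{eq:ss}
E^1_{p,q}=CH_p(X,p+q)\Longrightarrow G_{p+q}(X).
\end{equation}
This covers wild actions of finite groups, actions of arbitrary algebraic groups, and moduli stacks of finite type over $\ZZ$. We make no claim about convergence for unbounded $\delta$. For tame actions of finite groups on smooth varieties, over a field with enough roots of unity, Nguyen \cite{Ng} showed that \eqref{eq:ss} degenerates rationally. This fails for general stacks (Remark~\ref{rem:nondeg}).

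To our knowledge the result is new for schemes as well. Bloch \cite{Bl2} proved localization for the cycle complexes of quasi-projective schemes over a field. Levine \cite{Le1} obtained localization and the spectral sequence for schemes of finite type over a regular base of dimension at most one. Unless the base is semi-local, he replaces the homology of the cycle complex by Zariski hyperhomology. Taylor \cite{Ta} has recently derived a spectral sequence for separated schemes of finite type over $\ZZ$ from the slice filtration, again in terms of hyperhomology. Theorem~\ref{thm:loc} gives localization for the complexes themselves, on any noetherian stack. It follows that hyperhomology is not needed, over $\Spec\ZZ$ or elsewhere.

Our proof of localization follows the plan of \cite{Bl2,Le1}: blow up faces, then subdivide about a general point. Two things make it independent of a base. The blow-up is supplied by a form of tropical compactification (compare \cite{Te,Gu}), which we deduce from Abhyankar's inequality by compactness. The general point is kept as a free parameter and is specialized at the end along subschemes which are finite and free over $\ZZ$. This is a variant of the familiar use of transfers of coprime degrees over finite fields.

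To identify the layers we apply the tower twice, an idea from \cite{Le2}. We do not use the machinery of that paper. Instead we translate by vectors which vanish along a divisor, somewhat as in Kai's moving lemma \cite{Kai}. What remains is a computation for division algebras over semi-local simplices. Such algebras were treated by Kahn--Levine \cite{KL} and, for twisted group rings, in \cite{LS}. We give a short argument in the spirit of Suslin's rational contractibility \cite{Su}.

\section{$G$-theory of stacks}

A \emph{stack} will mean a quasi-separated algebraic stack with an \emph{atlas}, that is, a smooth surjection from a noetherian scheme. Unmarked products are over $\ZZ$. For $Y$ smooth over $\ZZ$, $\dim Y$ is the relative dimension.

We treat spectra and derived categories as $\infty$-categories, and we identify an abelian group with its Eilenberg--MacLane spectrum. A map of simplicial spectra is a \emph{weak equivalence} if its realization is an equivalence. For connective simplicial spectra it suffices that each $\pi_j$ gives a weak equivalence of simplicial abelian groups.

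We use the following standard facts (see \cite[Chapters 11 and 15]{LMB}, \cite[Appendix B]{Ry} and \cite{St}). The space of points of a stack $X$ is noetherian and sober. A quasi-coherent sheaf on $X$ is the union of its coherent subsheaves. A reduced stack has a dense open substack which is a gerbe over a scheme, and a gerbe is universally homeomorphic to its base. If we apply this to the closure of a point $x$ and pass to the generic fiber, we obtain the \emph{residual gerbe} $\cG_x$, a gerbe over a field $\kappa(x)$.

Let $G(X)$ be the $K$-theory spectrum of the coherent sheaves on $X$. For a closed subset $V$, let $G^V(X)$ be the $K$-theory of complexes with bounded coherent cohomology supported in $V$. These spectra are contravariant for morphisms of finite Tor-dimension. Give $V$ its reduced structure. The theorem of the heart \cite{Ba}, d\'evissage and localization \cite{Qu} give $G^V(X)\simeq G(V)$ and a fiber sequence of connective spectra
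\[
G^V(X)\to G(X)\to G(X\setminus V).
\]
If $X$ is reduced, $x_1,\dots,x_m$ are some of its generic points and $Y$ is of finite type over $\ZZ$, then
\begin{equation}\label{eq:cont}
\colim_O G(O\times Y)\simeq\bigoplus_i G(\cG_{x_i}\times Y),
\end{equation}
where $O$ runs over the open substacks containing all the $x_i$.

Let $\cG$ be a residual gerbe, over a field $\kappa$. There is a faithfully flat map $\Spec\kappa'\to\cG$ with $\kappa'/\kappa$ finite. So coherent sheaves on $\cG$ have finite length, and for a simple one $L$, the division algebra $D_L=\End(L)$ has finite dimension over $\kappa$.

\begin{lem}\label{lem:gerbe}
Let $A$ be a non-zero localization of a polynomial ring $\kappa[t_1,\dots,t_r]$. There is an equivalence, natural in the $\kappa$-algebra $A$,
\[
\bigoplus_L K(D_L\otimes_\kappa A)\simeq G(\cG\times_\kappa\Spec A),
\]
where $L$ runs over the isomorphism classes of simple coherent sheaves on $\cG$. The group $K_0(D_L\otimes_\kappa A)$ is infinite cyclic, generated by the free module of rank one.
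\end{lem}

\begin{proof}
A coherent sheaf $\cM$ on $\cG\times_\kappa\Spec A$ is an $A$-module in quasi-coherent sheaves on $\cG$. It is generated by a coherent subsheaf on $\cG$. A composition series of that subsheaf gives a finite filtration of $\cM$ whose graded pieces are quotients of sheaves $L\otimes_\kappa A$.

By d\'evissage we may therefore restrict to those $\cM$ which are semi-simple as sheaves on $\cG$. The functors $\Hom_\cG(L,-)$ identify their category with the direct sum, over $L$, of the categories of finitely generated right $D_L\otimes_\kappa A$-modules. The inverse is $N\mapsto N\otimes_{D_L}L$. The ring $D_L\otimes_\kappa A$ is a central localization of $D_L[t_1,\dots,t_r]$, so it is regular, and we may restrict to projective $N$. These give $A$-flat sheaves, whence naturality.

Finally, $K_0(D_L\otimes_\kappa A)$ is a quotient of $K_0(D_L[t_1,\dots,t_r])=\ZZ$. The rank over $A$ shows that the generator has infinite order.
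\end{proof}

\begin{cor}\label{cor:hi}
For every stack $X$, the pull-back $G(X)\to G(X\times\A^r)$ is an equivalence.
\end{cor}

\begin{proof}
Noetherian induction, localization and \eqref{eq:cont} reduce us to $X=\cG_x$. Now use Lemma~\ref{lem:gerbe} and the homotopy invariance of the $K$-theory of regular noetherian rings \cite{Qu}.
\end{proof}

\section{The homotopy coniveau tower}

\begin{defn}
A \emph{weak dimension function} on a noetherian scheme is an integer-valued function on its points which decreases strictly under proper specialization. A weak dimension function on a stack $X$ is a function of the form
\[
\delta(x)=\max\{\delta_0(\xi)\mid \xi\in X_0 \text{ lies over } x\},
\]
where $\delta_0$ is a weak dimension function on an atlas $X_0$.
\end{defn}

One can always take $\delta_0(\xi)=-\dim\cO_{X_0,\xi}$, which is bounded if $X_0$ has finite dimension. If $X$ is of finite type over a field and $X_0\to X$ has relative dimension $d$, then $\delta_0(\xi)=\dim\overline{\{\xi\}}-d$ gives $\delta(x)=\dim\overline{\{x\}}$. From now on every stack carries a weak dimension function, and locally closed substacks carry its restriction.

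Since generizations lift to $X_0$, the function $\delta$ also decreases strictly under proper specialization. For a subset $E$ put $\delta(E)=\max_{x\in E}\delta(x)$, with $\delta(\emptyset)=-\infty$. If $E$ is constructible, then $\delta(\overline E)=\delta(E)$.

Let $Y$ be of finite type over $\ZZ$. For $\eta\in X_0\times Y$ over $\xi\in X_0$, put
\[
\delta_0(\eta)=\delta_0(\xi)+\trdeg(\kappa(\eta)/\kappa(\xi)).
\]
This is again a weak dimension function. Indeed, let $\eta'$ be a proper specialization of $\eta$, lying over $\xi'$. The dimension inequality \cite[Theorem 15.5]{Ma} says
\[
\dim\cO_{\overline{\{\eta\}},\eta'}+\trdeg(\kappa(\eta')/\kappa(\xi'))\le
\dim\cO_{\overline{\{\xi\}},\xi'}+\trdeg(\kappa(\eta)/\kappa(\xi)),
\]
and $\dim\cO_{\overline{\{\xi\}},\xi'}\le\delta_0(\xi)-\delta_0(\xi')$. We thus get a weak dimension function $\delta$ on $X\times Y$. For constructible $E\subset X\times Y$ it satisfies
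\begin{equation}\label{eq:fiber}
\delta(E)=\max_{x\in X}\,(\delta(x)+\dim E_x),
\end{equation}
where $E_x\subset Y_K$ is the fiber over any $\Spec K\to X$ representing $x$.

Let $\Delta^r=\Spec\ZZ[t_0,\dots,t_r]/(\sum t_i-1)$. We call the structure maps of the cosimplicial scheme $\Delta^\bullet$ \emph{simplicial maps}. We write $g^{-1}E$ for $(1_X\times g)^{-1}E$, and $E\cap F$ for $E\cap(X\times F)$.

\begin{defn}
Let $Y$ be smooth over $\ZZ$ of pure dimension. A constructible subset $E\subset X\times Y$ is \emph{$p$-small} if $\delta(E)\le p+\dim Y$. A constructible subset $E\subset X\times\Delta^r$ is \emph{$p$-good} if $E\cap F$ is $p$-small in $X\times F$ for every face $F$, including $\Delta^r$ itself. Let $S_{(p)}(X,r)$ be the directed set of closed $p$-good subsets.
\end{defn}

By \eqref{eq:fiber}, $E$ is $p$-small if and only if
\begin{equation}\label{eq:codim}
\codim(E_x,Y_K)\ge\delta(x)-p\quad\text{for all }x.
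\end{equation}
So smallness is preserved by smooth pull-back in $Y$. A simplicial map is a smooth surjection onto a face. Hence $E$ is $p$-good if and only if $\alpha^{-1}E$ is $p$-small for all simplicial maps $\alpha$.

Let $\cP_p(X)$ be the category of pairs $(Y,V)$, with $Y$ open in an affine space over $\ZZ$ and $V\subset X\times Y$ closed and $p$-small. A morphism $(Y',V')\to(Y,V)$ is a map $g:Y'\to Y$ with $g^{-1}V\subset V'$. The map $1_X\times g$ factors as the graph embedding, which is cut out by a regular sequence of $\dim Y$ global functions, followed by a smooth projection. So it has finite Tor-dimension, and
\[
G(Y,V):=G^V(X\times Y)
\]
is a presheaf of spectra on $\cP_p(X)$. For any presheaf $\cF$ on $\cP_p(X)$ and $q\le p$, we have the simplicial object
\[
\cF_{(q)}(X,r):=\colim_{V\in S_{(q)}(X,r)}\cF(\Delta^r,V).
\]
The \emph{homotopy coniveau tower} of $X$ is
\[
\cdots\to G_{(p-1)}(X,\bullet)\to G_{(p)}(X,\bullet)\to\cdots,
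\]
and the cofiber of the displayed middle map is the layer $G_{(p/p-1)}(X,\bullet)$.

\begin{prop}\label{prop:ss}
If $\delta$ is bounded, there is a strongly convergent spectral sequence
\[
E^1_{p,q}=\pi_{p+q}|G_{(p/p-1)}(X,\bullet)|\Longrightarrow G_{p+q}(X).
\]
\end{prop}

\begin{proof}
For $p\ge\delta(X)$ we have $G_{(p)}(X,\bullet)=G(X\times\Delta^\bullet)$, whose realization is $G(X)$ by Corollary~\ref{cor:hi}. Let $d$ be the minimum of $\delta$. Then $G_{(p)}(X,r)=0$ for $r<d-p$, so $|G_{(p)}(X,\bullet)|$ is $(d-p)$-connective. Hence the spectral sequence of the tower converges strongly.
\end{proof}

\section{Local coefficients and the cycle class map}

\subsection{The local coefficients}
For a closed subset $V$, let $\Fil_d G_0(V)$ be the subgroup generated by the sheaves whose support has $\delta\le d$.

\begin{lem}\label{lem:fil}
\textup{(1)} Let $V\subset X$ be closed and $f$ a global function on $X$. The homomorphism $[\cM]\mapsto[\cM/f\cM]-[\ker(f|\cM)]$ sends $\Fil_dG_0(V)$ into $\Fil_{d-1}G_0(V\cap\{f=0\})$.

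\textup{(2)} For a morphism $g:(Y',V')\to(Y,V)$ in $\cP_p(X)$, the map $g^*$ sends $\Fil_{d+\dim Y}G_0(V)$ into $\Fil_{d+\dim Y'}G_0(V')$.
\end{lem}

\begin{proof}
(1) By additivity we may assume that $f$ is either nilpotent or injective on $\cM$. In the first case $\cM$ is supported on $\{f=0\}$, and the image of $[\cM]$ is zero. In the second case $f$ vanishes at no generic point of the support of $\cM$, so $\delta$ drops.

(2) Pull-back along $Y'\times Y\to Y$ raises $\delta$ by $\dim Y'$. By the Koszul complex, restriction to the graph is a composite of $\dim Y$ maps as in (1).
\end{proof}

For $(Y,V)$ in $\cP_p(X)$, localization and \eqref{eq:cont} give
\[
Z(Y,V):=G_0(V)/\Fil_{p+\dim Y-1}G_0(V)=\bigoplus_{y\in V,\ \delta(y)=p+\dim Y}G_0(\cG_y).
\]
By Lemma~\ref{lem:fil}, $Z$ is a presheaf on $\cP_p(X)$.

\begin{defn}
The \emph{cycle complex} $z_p(X,\bullet)$ is the simplicial abelian group $Z_{(p)}(X,\bullet)$. The \emph{higher Chow groups of Bredon type} are $CH_p(X,r):=\pi_r z_p(X,\bullet)$.
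\end{defn}

Let $X=[X_0/H]$, with $H$ finite and $X_0$ of finite type over a field. A point of $X\times\Delta^r$ is then the orbit of a point $\eta$ of $X_0\times\Delta^r$, and its residual gerbe is $[\Spec\kappa(\eta)/H_\eta]$. So $z_p(X,\bullet)$ is the complex of \cite{LS}. For a scheme with its usual dimension function it is the complex of \cite{Bl1,Le1}.

\subsection{The cycle map}
The map of presheaves $G\to\pi_0G\to Z$ induces a map $G_{(p)}(X,\bullet)\to z_p(X,\bullet)$. Since $Z$ vanishes on $\cP_{p-1}(X)$, we obtain the \emph{cycle map}
\[
cl_p:G_{(p/p-1)}(X,\bullet)\to z_p(X,\bullet).
\]
The following is our main result.

\begin{theorem}\label{thm:main}
Let $X$ be a noetherian algebraic stack with a weak dimension function. Then $cl_p$ is a weak equivalence for every $p\in\ZZ$.
\end{theorem}

Together with Proposition~\ref{prop:ss} it yields:

\begin{cor}
If $\delta$ is bounded, there is a strongly convergent spectral sequence $E^1_{p,q}=CH_p(X,p+q)\Longrightarrow G_{p+q}(X)$.
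\end{cor}

\begin{rem}\label{rem:nondeg}
The spectral sequence need not degenerate rationally, even for a smooth quotient stack. Let $X=[\mathfrak{sl}_2/\SL_2]$ over $\mathbb C$, with the usual dimension. The origin has $\delta=-3$, and every other point has $\delta\ge-1$. So $z_{-3}(X,0)$ is the representation ring $R(\SL_2)$, and $z_{-3}(X,1)$ consists of constant cycles. Hence $E^1_{-3,3}=R(\SL_2)$ has infinite rank. By the Koszul resolution, the class in $G_0(X)$ of a sheaf supported at the origin is a multiple of $\sum(-1)^i[\Lambda^i\mathfrak{sl}_2^\vee]=0$. Thus $E^\infty_{-3,3}=0$.
\end{rem}

For the proof of Theorem~\ref{thm:main}, let $\Gamma$ be the fiber of $G\to Z$ on $\cP_p(X)$. It is a presheaf of connective spectra which agrees with $G$ on $\cP_{p-1}(X)$. The fiber of $|cl_p|$ is therefore
\[
C_p(X):=\operatorname{cofib}\big(|\Gamma_{(p-1)}(X,\bullet)|\to|\Gamma_{(p)}(X,\bullet)|\big),
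\]
and we must show that $C_p(X)=0$. We prove localization in the next section. We then reduce to the case $\delta(X)\le p$, in which only generic points contribute, and treat that case in the last section.

\section{Localization}

\begin{theorem}\label{thm:loc}
Let $X$ be a noetherian algebraic stack with a weak dimension function, and let $W$ be a closed substack with open complement $U$. For every $p$, the sequences
\begin{gather*}
G_{(p)}(W,\bullet)\to G_{(p)}(X,\bullet)\to G_{(p)}(U,\bullet),\\
z_p(W,\bullet)\to z_p(X,\bullet)\to z_p(U,\bullet)
\end{gather*}
become fiber sequences after realization.
\end{theorem}

For a presheaf $\cF$ on $\cP_p(U)$ put
\[
\cF_{(p)}(U^X,r):=\colim_{V\in S_{(p)}(X,r)}\cF(\Delta^r,V|_U).
\]
For $\cF=G$, $Z$ or $\Gamma$ we have fiber sequences
\begin{equation}\label{eq:termwise}
\cF_{(p)}(W,r)\to\cF_{(p)}(X,r)\to\cF_{(p)}(U^X,r),
\end{equation}
because there is such a sequence for each $V$. So the theorem says that the cofiber $Q_p^\cF(X,U)$ of $|\cF_{(p)}(U^X,\bullet)|\to|\cF_{(p)}(U,\bullet)|$ is zero for $\cF=G$ and $\cF=Z$.

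\subsection{Parameters}
Let $P=\A^1_\ZZ\setminus\{0,1\}$. A \emph{map with parameters} $Y'\to Y$ is a morphism $P^N\times Y'\to Y$ for some $N$. A \emph{subset with parameters} of $X\times Y$ is a subset of $X\times P^N\times Y$. We identify each of these with its pull-backs under the projections $P^{N'}\to P^N$ to the first $N$ factors. Composites and inverse images are formed over $P^N$. \emph{New parameters} are coordinates on $P^{N'}$ which have not yet been used.

A subset with parameters is $p$-small if it is $p$-small in $X\times(P^N\times Y)$, and goodness is defined from this as before. These notions, and the formation of closures, are compatible with enlarging $N$.

A tilde will denote the colimit over $N$ of a construction applied to $X\times P^N$, with the index raised by $N$. For example, $\tilde C_p(X)=\colim_N C_{p+N}(X\times P^N)$. Likewise $\tilde\cF_{(p)}(X,r)$ is the colimit of the $\cF(P^N\times\Delta^r,V)$ over all closed $p$-good subsets $V$ with parameters.

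\begin{lem}\label{lem:inj}
The maps $C_p(X)\to\tilde C_p(X)$ and $Q^\cF_p(X,U)\to\tilde Q^\cF_p(X,U)$, for $\cF=G,Z$, are injective on homotopy groups.
\end{lem}

\begin{proof}
It suffices to treat a single parameter $c$. Let $f\in\ZZ[c]$ be monic of degree $m$, with $f(0)=f(1)=1$. Then $\{f=0\}$ is a closed subscheme of $P$ which is finite and free of degree $m$ over $\ZZ$.

Call a closed subset $V$ of $X\times P\times\Delta^r$, or of $U\times P\times\Delta^r$, \emph{transverse to $f$} if for every face $F$ the function $f$ vanishes at no generic point of $V\cap F$. This property is preserved by simplicial pull-back, by finite unions and by restriction to $U$. It holds if $V$ does not involve the parameter.

If $V$ is $q$-good and transverse to $f$, then the image $V_f$ of $V\cap\{f=0\}$ under the projection forgetting $P$ is closed and $q$-good. Derived restriction to $\{f=0\}$, followed by push-forward, gives maps
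\[
\tr_f:G(P\times\Delta^r,V)\to G(\Delta^r,V_f).
\]
By base change these are compatible with the simplicial structure. By Lemma~\ref{lem:fil}(1) they induce maps on $Z$, and hence on $\Gamma$. So $\tr_f$ is defined on the version of $C_{p+1}(X\times P)$, or of $Q^\cF_{p+1}(X\times P,U\times P)$, built from supports transverse to $f$.

The composite $\tr_f\circ\pr^*$ is induced by $\cM\mapsto\cM\otimes\ZZ[c]/(f)\cong\cM^m$. It becomes an equivalence after inverting $m$, since it does so on each $G(\Delta^r,V)$ and each $Z(\Delta^r,V)$.

Given finitely many $V$, there is an $f$ of any sufficiently large degree to which all of them are transverse. Indeed, $f$ has to avoid finitely many prime ideals of $\ZZ[c]$, and we may enlarge these to maximal ideals. Each maximal ideal contains a monic polynomial. Let $h$ be the product of these polynomials with $c(c-1)$, and take $f=1+c^{m-\deg h}h$.

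Now let $a$ be a homotopy class with $\pr^*a=0$. Homotopy groups commute with filtered colimits. So $\pr^*a$ already vanishes if we use only the supports generated, under the three operations above, by finitely many $V$ and by those not involving the parameter. Hence $\tr_f\pr^*a=0$ for some $f$ of each large degree $m$. Thus $a$ is killed by a power of $m$ and by a power of $m+1$, and $a=0$.
\end{proof}

Theorem~\ref{thm:loc} is now a consequence of the following moving lemma, with $T=\emptyset$. The set $T$ will be used in Section~\ref{sec:red}.

\begin{prop}\label{prop:move}
Let $\cF$ be a presheaf of connective spectra on $\cP_p(U)$. Then
\[
\tilde\cF_{(p)}(U^X,\bullet)\to\tilde\cF_{(p)}(U,\bullet)
\]
is a weak equivalence. The same holds if on both sides we allow only supports which do not meet the inverse image of a given closed subset $T\subset X$ contained in $U$.
\end{prop}

The proof takes up the rest of this section.

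\subsection{Simplices in good position}
Let $Y$ be an affine space and $E\subset X\times Y$ a constructible subset with parameters. Let $\Sing^E(Y)$ be the simplicial set of maps with parameters $g:\Delta^r\to Y$ for which $g^{-1}E$ is $p$-good.

\begin{lem}\label{lem:cone}
If $E$ is $p$-small, then $\Sing^E(Y)$ is weakly contractible.
\end{lem}

\begin{proof}
Let $B$ be a finite subcomplex. Let $c$ be a point of $Y$ whose coordinates are new parameters. By \eqref{eq:codim}, $c$ is a vertex of $\Sing^E(Y)$. For $g\in B_r$ and a simplicial map $\lambda:\Delta^r\to\Delta^1\cong\A^1$, put
\[
h(g,\lambda)=(1-\lambda)g+\lambda c.
\]
Over $\{\lambda=0\}$, the inverse image of $E$ under this map is contained in $g^{-1}E$. Over $\{\lambda\ne0\}$ the map is smooth, because of the parameters $c$. So $h(g,\lambda)^{-1}E$ is $p$-small. The faces of $h(g,\lambda)$ have the same form, so this set is $p$-good. Thus $h$ is a homotopy in $\Sing^E(Y)$ from the inclusion of $B$ to a constant map.
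\end{proof}

\subsection{Toric compactifications}
Let $\T=\G_m^n$, with characters $\chi^m$ for $m\in\ZZ^n$. For $M\ge1$, let $\Sigma_M$ be the complete fan in $\RR^n$ cut out by the hyperplanes $m^\perp$ with $0<\max_i|m_i|\le M$. Vectors lie in a common cone of $\Sigma_M$ if and only if no such $m$ is positive on one of them and negative on another. Let $\overline\T_M$ be the associated toric scheme over $\ZZ$. Its orbit $O_\sigma$ is a torus of dimension $n-\dim\sigma$.

We use \emph{Abhyankar's inequality} \cite[Theorem 1]{Ab}: if a valuation of the fraction field of a noetherian local domain $R$ dominates $R$, then its value group has rational rank at most $\dim R$.

\begin{lem}\label{lem:trop}
Let $E\subset X\times\T$ be constructible and $p$-small. For all large $M$, the closure of $E$ in $X\times\overline\T_M$ meets each $X\times O_\sigma$ in a $p$-small set.
\end{lem}

\begin{proof}
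Closures commute with pull-back to an atlas, so we may assume that $X$ is a scheme. We may also assume that $E$ is an integral closed subscheme of $X\times\T$. Let $E_M$ be its closure in $X\times\overline\T_M$. For $w\in E_M$ lying over $O_\sigma$, put $e(w)=\delta(w)+\dim\sigma$, and let
\[
B_M=\{w\in E_M\mid e(w)>\delta(E)\}.
\]
Since $\delta(E)\le p+n$, it suffices to show that $B_M$ is empty for large $M$.

Let $w'\in E_{M+1}$ lie over $O_{\sigma'}$ and map to $w$. The map $O_{\sigma'}\to O_\sigma$ has relative dimension $\dim\sigma-\dim\sigma'$, so $e(w')\le e(w)$. Hence $B_{M+1}$ maps to $B_M$.

For each $d$, the set $\{\delta\le d\}$ in $E_M$ is a union of closed subsets, so it is open in the constructible topology. The orbits are constructible. So $B_M$ is closed in the constructible topology, and is a compact Hausdorff space. If no $B_M$ is empty, there is therefore a compatible system of points $w_M\in B_M$.

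The rings $\cO_{E_M,w_M}$ form a chain of local subrings of the function field of $E$, each dominating the previous one. Choose a valuation $v$ dominating their union, and let
\[
\Lambda=\{m\in\ZZ^n\mid v(\chi^m)=0\}.
\]
Take $M$ so large that $\Lambda$ has a basis with entries bounded by $M$, and let $w_M$ lie over $O_\sigma$. For $m$ in this basis, one of $\chi^{\pm m}$ is regular along $O_\sigma$. It has valuation zero, so it is a unit at $w_M$. Hence $m\in\sigma^\perp$. Abhyankar's inequality now gives
\[
\dim\sigma\le n-\operatorname{rank}\Lambda\le\dim\cO_{E_M,w_M}\le\delta(E)-\delta(w_M).
\]
This contradicts $w_M\in B_M$. So some $B_M$ is empty, and then so are all later ones.
\end{proof}

For vectors $a_1,\dots,a_n\in\NN^n$ define
\[
\mu_a:\T\times\A^n\to\A^n,\qquad \mu_a(c,u)_i=c_i\prod_ju_j^{a_{ji}}.
\]

\begin{lem}\label{lem:mono}
Let $E\subset X\times\A^n$ be constructible, and suppose that it meets every coordinate subspace in a $p$-small set. Then the following holds for all large $M$. If the $a_j$ lie in a common cone of $\Sigma_M$, then $\mu_a^{-1}E$ is contained in a closed subset $E'\subset X\times\T\times\A^n$ whose pull-back to $X\times\T\times Y$ is $p$-small for every morphism $Y\to\A^n$ from an affine space $Y$.
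\end{lem}

\begin{proof}
For $I\subset\{1,\dots,n\}$, let $\T^I\subset\A^n$ be the locus where exactly the coordinates in $I$ are non-zero. Let $E_I=E\cap\T^I$, and let $\overline E_I$ be its closure in $X\times\overline{\T^I}_M$. Take $M$ so large that Lemma~\ref{lem:trop} applies to every $E_I$.

The projections of the $a_j$ to $\ZZ^I$ lie in a common cone of the fan of $\overline{\T^I}_M$. So the restriction of $\pr_I\circ\mu_a$ to $\T\times\G_m^n$ extends to a morphism
\[
\nu_I:\T\times\A^n\to\overline{\T^I}_M,\qquad\nu_I(c,u)=\pr_I(c)\cdot\nu_I(1,u).
\]
By density, $\nu_I$ agrees with $\pr_I\circ\mu_a$ on the whole open set where the latter takes values in $\T^I$. Hence $\mu_a^{-1}E$ is contained in $E':=\bigcup_I\nu_I^{-1}\overline E_I$.

Let $(x,u)$ be a point of $X\times\A^n$ with values in a field $K$. Then $\nu_I(-,u)$ is a flat map from $\T_K$ onto an orbit. By \eqref{eq:codim} and Lemma~\ref{lem:trop}, the fiber of $E'$ over $(x,u)$ has codimension at least $\delta(x)-p$ in $\T_K$. This condition on fibers is preserved by pull-back along $Y\to\A^n$, and it implies $p$-smallness.
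\end{proof}

\subsection{Subdivision}
Let $g:\Delta^n\to\Delta^n$ be a map with parameters. Set all parameters equal to $1/2$, and let $J(g)$ be the integral of $g^*(dt_1\wedge\dots\wedge dt_n)$ over the standard real $n$-simplex. Extend $J$ linearly to chains. It vanishes on simplices which factor through a proper face. By Stokes' theorem it vanishes on boundaries. Also $J(\id)\ne0$.

\begin{lem}\label{lem:subdiv}
Let $n\ge1$, and let $E\subset X\times\Delta^n$ be a $p$-good constructible subset with parameters. There is an integral linear combination $\phi$ of maps with parameters $\Delta^n\to\Delta^n$ such that
\begin{enumerate}
\item the closure of $g^{-1}E$ is $p$-good for every $g$ occurring in $\phi$;
\item every simplex occurring in $\partial\phi$ factors through a proper face;
\item $J(\phi)=J(\id)$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $X$ by $X\times P^N$ and $p$ by $p+N$, we may assume that $E$ involves no parameters. Let $\square^n=\A^n$, with faces given by setting some of the coordinates $x_i$ equal to $0$ or $1$. Define $\psi:\square^n\to\Delta^n$ by
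\[
t_i+\dots+t_n=x_1\cdots x_i\qquad(1\le i\le n).
\]
It sends each proper face of the cube into a proper face of the simplex.

Stratify the cube by requiring each $x_i$ to be $0$, to be $1$, or to be different from both. On a given stratum, let $j$ be the first index with $x_j=0$, and put $j=n+1$ if there is none. On this stratum, $\psi$ is the projection to the non-constant coordinates $x_i$ with $i<j$, followed by an open immersion into a face of $\Delta^n$. The inverse of this immersion is given by $x_i=(t_i+\dots+t_n)/(t_{i-1}+\dots+t_n)$. So $\psi^{-1}E$ is $p$-small on each stratum, and hence on each face of the cube.

Choose $M$ so that Lemma~\ref{lem:mono} applies to $\psi^{-1}E$ in each of the $2^n$ coordinate systems obtained by replacing some of the $x_i$ by $1-x_i$. Choose a simplicial fan refining $\Sigma_M$. Let $\sigma$ be a maximal cone of it, with primitive generators $a_1,\dots,a_n$. It lies in an orthant. With parameters $c_1,\dots,c_n$, define $\mu_\sigma:\square^n\to\square^n$ by
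\begin{align*}
x_i&=c_i\prod_ju_j^{a_{ji}}&&\text{if $a_{ji}\ge0$ for all $j$},\\
1-x_i&=(1-c_i)\prod_ju_j^{-a_{ji}}&&\text{if $a_{ji}\le0$ for all $j$}.
\end{align*}

Let $\tau_n=\sum_\pi\sgn(\pi)\tau_\pi$ be the standard triangulation of the cube. Here $\pi$ runs over the permutations, and $\tau_\pi:\Delta^n\to\square^n$ is the affine map with vertices $0$, $e_{\pi(1)}$, $e_{\pi(1)}+e_{\pi(2)}$, and so on. Permuting the coordinates multiplies $\tau_n$ by the sign of the permutation. If $\iota_{j,0}$ and $\iota_{j,1}$ are the inclusions of the faces $u_j=0$ and $u_j=1$, then
\[
\partial\tau_n=\sum_j(-1)^j(\iota_{j,0}-\iota_{j,1})\circ\tau_{n-1}.
\]
We put
\[
\phi=\sum_\sigma\sgn\det(a_1,\dots,a_n)\;\psi\circ\mu_\sigma\circ\tau_n.
\]
Each summand is independent of the order of the generators.

For (1), note that in the appropriate coordinate system $\mu_\sigma$ is the restriction of a map $\mu_a$, with the $a_j$ in a common cone of $\Sigma_M$, along an open immersion $P^n\to\T$. So the closure of $(\psi\mu_\sigma\tau_\pi)^{-1}E$ lies in the pull-back under $\tau_\pi$ of the set $E'$ of Lemma~\ref{lem:mono}. That pull-back is $p$-small on every face.

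For (2), the face $u_j=0$ is mapped into a proper face of the cube, because $a_j\ne0$. The restriction of $\mu_\sigma$ to $u_j=1$ depends only on the $a_l$ with $l\ne j$. Indeed, if their $i$-th entries all vanish, both formulas give $x_i=c_i$. The cone spanned by these $a_l$ is a facet of exactly two maximal cones. They lie on opposite sides of it, so their contributions cancel.

For (3), set all $c_i=1/2$. Let $\ell:\RR\to(0,1)$ be the decreasing homeomorphism equal to $e^{-y}/2$ for $y\ge0$ and to $1-e^y/2$ for $y\le0$. Then
\[
\mu_\sigma(e^{-y_1},\dots,e^{-y_n})=\ell\Big(\sum_jy_ja_j\Big)\qquad(y_j>0),
\]
with $\ell$ applied to each coordinate. So the $\mu_\sigma$ map $(0,1)^n$ diffeomorphically onto disjoint open sets, which fill $(0,1)^n$ up to measure zero. The Jacobian of $\mu_\sigma$ has the sign of $\det(a_1,\dots,a_n)$. Finally, $\psi$ is an orientation-preserving diffeomorphism from $(0,1)^n$ to the open real simplex. This gives (3).
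\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
We may assume that $\cF$ takes values in abelian groups. Consider the category of pairs $(Y,V)$, where $Y$ is an affine space and $V\subset U\times Y$ is a closed $p$-small subset with parameters which misses $T$. Its morphisms are the maps with parameters, subject to the same condition on supports as before. Both sides of the proposition depend only on the presheaf $(Y,V)\mapsto\colim_N\cF(P^N\times Y,V)$ on this category. They are exact functors of this presheaf, and they commute with direct sums. Every presheaf has a resolution by direct sums of free representable ones. So it suffices to treat the free presheaf represented by a pair $(Y,V)$.

In that case the map is $\ZZ[A]\to\ZZ[B]$. Here $B=\Sing^V(Y)$, and $A\subset B$ consists of those $g$ for which the closure of $g^{-1}V$ over $X$ is $p$-good. These closures miss $T$ automatically. We must show that $\ZZ[B]/\ZZ[A]$ is acyclic. The closure of a $p$-small set is $p$-small, so $A_0=B_0$.

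Let $n\ge1$. Represent a class in $H_n(\ZZ[B]/\ZZ[A])$ by a normalized cycle, that is, by $b\in\ZZ[B_n]$ with $d_ib\in\ZZ[A_{n-1}]$ for every $i$. Let $E\subset X\times\Delta^n$ be the union of the following sets:
\begin{itemize}
\item $g^{-1}V$, for $g$ occurring in $b$;
\item the closure of $h^{-1}V$ over $X$, placed on the $i$-th face, for $0\le i\le n$ and $h$ occurring in $d_ib$.
\end{itemize}
Then $E$ is constructible and $p$-good.

For a face $F$ of $\Delta^n$ let $\cS(F)=\Sing^{E\cap F}(F)$. Let $\cS=\cS(\Delta^n)$, and let $\partial\cS$ be the union of the $\cS(F)$ over the proper faces. Each $\cS(F)$ is weakly contractible by Lemma~\ref{lem:cone}, and $\cS(F)\cap\cS(F')=\cS(F\cap F')$. The identity of $\Delta^n$ lies in $\cS$. By Mayer--Vietoris, it defines a homology isomorphism $(\Delta[n],\partial\Delta[n])\to(\cS,\partial\cS)$. So $H_n(\cS,\partial\cS)$ is infinite cyclic, generated by $[\id]$, and $J$ is injective on it. The chain $\phi$ of Lemma~\ref{lem:subdiv} therefore satisfies $[\phi]=[\id]$ in this group.

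The assignment $g\mapsto b\circ g$ is a chain map $\ZZ[\cS]\to\ZZ[B]$. It sends $\ZZ[\partial\cS]$ into $\ZZ[A]$. Indeed, if $g\in\cS$ is the composite of a map $g'$ with the inclusion of the $i$-th face, then $b\circ g=(d_ib)\circ g'$. For $h$ occurring in $d_ib$, the closure of $(hg')^{-1}V$ is contained in the $p$-good set $g^{-1}E$.

We thus obtain a homomorphism $H_n(\cS,\partial\cS)\to H_n(\ZZ[B]/\ZZ[A])$, which sends $[\id]$ to $[b]$. It sends $[\phi]$ to zero, because $b\circ\phi\in\ZZ[A]$ by Lemma~\ref{lem:subdiv}(1). Hence $[b]=0$.
\end{proof}

This completes the proof of Theorem~\ref{thm:loc}.

\begin{cor}
The complexes $z_p(-,\bullet)$ satisfy the Mayer--Vietoris property for open substacks of $X$. If $X$ is a noetherian scheme of finite dimension, then
\[
CH_p(X,r)\cong\mathbb H^{-r}(X_{\mathrm{Zar}},z_p(-,\bullet)).
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:loc}, the restrictions from $U_1\cup U_2$ to $U_1$ and from $U_2$ to $U_1\cap U_2$ both have fiber $z_p(U_2\setminus U_1,\bullet)$. The second statement follows by the descent theorem of Brown and Gersten \cite{BG}.
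\end{proof}

\section{Reduction to the point}\label{sec:red}

\begin{prop}\label{prop:red}
Suppose that $C_{p'}(X')=0$ for all stacks $X'$ and all $p'\ge\delta(X')$. Then $C_p(X)=0$ for all $X$ and $p$.
\end{prop}

The hypothesis applies to any $W\in S_{(p)}(X,r)$, with $p'=p+r$. So we would like to factor the identity of $C_p(X)$ through the spectra $C_{p+r}(W)$. These are not functorial for face maps, and we replace them by spectra with supports in a tube around $W$.

Fix $X$ and $p$. Let $q$ be $p-1$ or $p$, and let $\varepsilon$ be the coordinate on $\G_m\subset\A^1$. For $W\in S_{(p)}(X,r)$, consider the following conditions on a closed subset with parameters $V\subset X\times(\G_m\times\Delta^r\times\Delta^s)$.
\begin{itemize}
\item[(a)] For all simplicial maps $\alpha:\Delta^m\to\Delta^r$ and $\beta:\Delta^m\to\Delta^s$, the set $(\alpha,\beta)^{-1}V$ is $q$-small in $X\times(\G_m\times\Delta^m)$.
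\item[(a$'$)] For all simplicial maps $\beta:\Delta^m\to\Delta^s$, the set $(1\times\beta)^{-1}V$ is $q$-small in $X\times(\G_m\times\Delta^r\times\Delta^m)$.
\item[(b)] The closure of $V$ in $X\times\A^1\times\Delta^r\times\Delta^s$ meets $\{\varepsilon=0\}$ only in points lying over $W$.
\end{itemize}
Condition (a) implies (a$'$), since there is an isomorphism $\Delta^{r+m}\to\Delta^r\times\Delta^m$ whose two components are simplicial. Let $B^W_q(s)$ be the colimit of
\[
\Gamma(P^N\times\G_m\times\Delta^r\times\Delta^s,V)
\]
over $N$ and over all $V$ satisfying (a) and (b). Define $B'^W_q(s)$ in the same way, using (a$'$) and (b). Both are simplicial spectra in $s$.

\begin{lem}\label{lem:translate}
The map $B^W_q(\bullet)\to B'^W_q(\bullet)$ is a weak equivalence.
\end{lem}

\begin{proof}
Fix $j$. Let $\iota:A_N\to A'_N$ be the map of simplicial abelian groups obtained by taking $\pi_j$ and using only the first $N$ parameters. Identify $\Delta^r$ with $\A^r$, and let $c\in P^r$ consist of the next $r$ parameters. For a simplicial map $\lambda:\Delta^s\to\Delta^1\cong\A^1$, put
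\[
h_\lambda(\varepsilon,y,u)=(\varepsilon,\;y+\lambda(u)\,\varepsilon\,c,\;u),\qquad y\in\Delta^r,\ u\in\Delta^s.
\]
For $\beta$ simplicial we have $h_\lambda\circ(1\times\beta)=(1\times\beta)\circ h_{\lambda\beta}$. The map $h_\lambda$ is an automorphism with parameters. It extends over $\varepsilon=0$, where it is the identity. So $h_\lambda^{-1}$ preserves (a$'$) and (b).

Suppose that $V$ satisfies (a$'$), and consider $(\alpha,\beta)^{-1}h_\lambda^{-1}V$. Over the open set $\{\lambda\beta\ne0\}$ of $\Delta^m$, the map
\[
(\varepsilon,c,u)\mapsto(\varepsilon,\;\alpha(u)+\lambda\beta(u)\,\varepsilon\,c,\;u)\in\G_m\times\Delta^r\times\Delta^m
\]
is an open immersion. So this part of our set is $q$-small, by (a$'$). The part over $\{\lambda\beta=0\}$ is contained in $(\alpha,\beta)^{-1}V$. Hence $h_\lambda^{-1}V$ satisfies (a) if $V$ does, and it always satisfies (a) if $\lambda$ is the constant map $1$.

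So $h_1^*$ is a simplicial map $\rho:A'_N\to A_{N+r}$. The maps $h_\lambda^*$ give simplicial homotopies from $\iota\rho$ and $\rho\iota$ to the transition maps $A'_N\to A'_{N+r}$ and $A_N\to A_{N+r}$. Thus $\iota$ becomes a weak equivalence in the colimit over $N$.
\end{proof}

In the next lemma, the presheaf $\Gamma$ of the stack $W\times\G_m$ is formed with index $p+r+1$.

\begin{lem}\label{lem:tube}
Push-forward gives a weak equivalence
\[
\tilde\Gamma_{(q+r+1)}(W\times\G_m,\bullet)\to B'^W_q(\bullet).
\]
\end{lem}

\begin{proof}
Let $O$ be the complement of $W$ in $X\times\Delta^r$, and put
\[
X'=(X\times\Delta^r\times\A^1)\setminus(W\times0),\qquad U=O\times\A^1,\qquad T=O\times0.
\]
Then $T$ is closed in $X'$ and contained in $U$, and $X'\setminus U=W\times\G_m$. The sets $V$ satisfying (a$'$) and (b) are exactly the closed $(q+r+1)$-good subsets with parameters of $X'\times\Delta^s$ which miss $T$. The spectrum $\Gamma$ depends only on an open neighborhood of the support.

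As in \eqref{eq:termwise}, the cofiber of our map is therefore the version of $\tilde\Gamma_{(q+r+1)}(U^{X'},\bullet)$ with supports missing $T$. By Proposition~\ref{prop:move}, this is weakly equivalent to the version of $\tilde\Gamma_{(q+r+1)}(U,\bullet)$ with supports missing $T$.

To contract the latter, use the maps
\[
h_\lambda:\A^1\times\Delta^s\to\A^1\times\Delta^s,\qquad h_\lambda(\varepsilon,u)=(\lambda(u)\,\varepsilon,u),
\]
with $\lambda:\Delta^s\to\Delta^1$ simplicial. Let $V\subset O\times\A^1\times\Delta^s$ be good and disjoint from $\{\varepsilon=0\}$. Then $h_\lambda^{-1}V$ is also disjoint from $\{\varepsilon=0\}$. It is empty over $\{\lambda=0\}$, and $h_\lambda$ is an automorphism over $\{\lambda\ne0\}$. So $h_\lambda^{-1}V$ is good. On each $\pi_j$, the maps $h_\lambda^*$ thus form a simplicial homotopy from the identity to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
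Put
\[
B_q(r,s)=\colim_{W\in S_{(p)}(X,r)}B^W_q(s).
\]
Condition (a) is stable under simplicial pull-back in both variables. Condition (b) is too, if we pull back $W$ along with $V$. So $B_q$ is a bisimplicial spectrum.

By Lemmas~\ref{lem:translate} and~\ref{lem:tube}, the cofiber of $|B^W_{p-1}(\bullet)|\to|B^W_p(\bullet)|$ is
\[
\tilde C_{p+r+1}(W\times\G_m)=\colim_N C_{p+r+1+N}(W\times\G_m\times P^N).
\]
This vanishes by hypothesis, since $\delta(W)\le p+r$. Hence $|B_{p-1}|\to|B_p|$ is an equivalence.

If $V\in S_{(q)}(X,r)$, then $V\times\G_m\times\Delta^s$ satisfies (a), and it satisfies (b) with $W=V$. By (a), restriction to the diagonal of $\Delta^r\times\Delta^r$ sends the supports defining $B_q(r,r)$ to good ones. We obtain maps of simplicial spectra
\[
\Gamma_{(q)}(X,r)\to B_q(r,r)\to\tilde\Gamma_{(q+1)}(X\times\G_m,r),
\]
compatible with the passage from $q=p-1$ to $q=p$. Their composite is the pull-back along the projection. The realization of a bisimplicial spectrum is that of its diagonal. So the pull-back $C_p(X)\to\tilde C_{p+1}(X\times\G_m)$ factors through zero.

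Restricting to $P\subset\G_m$, we find that the pull-back from $C_p(X)$ to $\tilde C_{p+1}(X\times P)=\tilde C_p(X)$ is zero. By Lemma~\ref{lem:inj} it is injective on homotopy groups. So $C_p(X)=0$.
\end{proof}

\section{The case of the point}

For a field $\kappa$, let $\cO_{\kappa,r}$ be the semi-local ring of $\Delta^r_\kappa$ at its vertices. Simplicial maps send vertices to vertices, so these rings form a simplicial ring.

\begin{lem}\label{lem:semilocal}
Let $D$ be a finite-dimensional $\kappa$-algebra, and put $R_r=D\otimes_\kappa\cO_{\kappa,r}$. Then $|\tau_{\ge1}K(R_\bullet)|=0$.
\end{lem}

\begin{proof}
The simplicial ring $M_n(R_\bullet)$ has $\pi_0=0$, because $t_0$ joins $0$ to $1$. So it is a contractible Kan complex. For $r\ge1$, any map $\partial\Delta[r]\to\GL_n(R_\bullet)$ therefore extends to a matrix $g\in M_n(R_r)$.

All vertices of $\Delta^r$ lie on the boundary, so $g$ is invertible modulo each maximal ideal of $\cO_{\kappa,r}$. As $M_n(R_r)$ is a finite $\cO_{\kappa,r}$-algebra, $g$ is invertible. Thus $\GL_n(R_\bullet)$ is a contractible Kan complex, and $|B\GL(R_\bullet)|$ is contractible.

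The natural map $B\GL(R_r)\to\Omega^\infty\tau_{\ge1}K(R_r)$ is a homology isomorphism for each $r$. The functor $\Omega^\infty$ commutes with realizations of connective spectra. So $\Omega^\infty|\tau_{\ge1}K(R_\bullet)|$ is a connected acyclic infinite loop space, and is therefore contractible.
\end{proof}

\begin{prop}\label{prop:point}
If $\delta(X)\le p$, then $C_p(X)=0$.
\end{prop}

\begin{proof}
By d\'evissage we may assume that $X$ is reduced. Let $x_1,\dots,x_m$ be the points with $\delta(x_i)=p$. They are generic points of $X$. Put $\kappa_i=\kappa(x_i)$.

The set $X\times\Delta^r$ is $p$-good. By \eqref{eq:codim}, a closed subset $V$ is $(p-1)$-good if and only if no fiber $V_{x_i}$ contains a vertex. Among these $V$ are the sets $X'\times\Delta^r$, with $X'$ closed and containing no $x_i$. Among them also is the closure of any closed subset of $\cG_{x_i}\times\Delta^r$ which misses the vertices. Localization, passage to the limit and Lemma~\ref{lem:gerbe} now give equivalences of simplicial spectra
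\begin{align*}
G_{(p/p-1)}(X,r)&\simeq\colim_{V\in S_{(p-1)}(X,r)}G((X\times\Delta^r)\setminus V)\\
&\simeq\bigoplus_iG(\cG_{x_i}\times_{\kappa_i}\Spec\cO_{\kappa_i,r})
\simeq\bigoplus_i\bigoplus_LK(D_L\otimes_{\kappa_i}\cO_{\kappa_i,r}).
\end{align*}

The points contributing to $z_p(X,r)$ are the generic points of the $\cG_{x_i}\times\Delta^r$. Their residual gerbes are $\cG_{x_i}\times_{\kappa_i}\Spec\kappa_i(\Delta^r)$. So, by Lemma~\ref{lem:gerbe} again, $cl_p$ is the sum of the maps
\[
K(D_L\otimes_{\kappa_i}\cO_{\kappa_i,r})\to K_0(D_L\otimes_{\kappa_i}\kappa_i(\Delta^r))=\ZZ,
\]
and these are isomorphisms on $\pi_0$. The fiber of $cl_p$ is thus a sum of simplicial spectra $\tau_{\ge1}K(D_L\otimes_{\kappa_i}\cO_{\kappa_i,\bullet})$. Its realization is zero by Lemma~\ref{lem:semilocal}.
\end{proof}

Propositions~\ref{prop:red} and~\ref{prop:point} together prove Theorem~\ref{thm:main}.

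\end{document}
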